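\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ncl}{\mathrm{ncl}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Cl}{\mathrm{Cl}}
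\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Leopoldt-type theorems for arbitrary Galois extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all finite Galois extensions $K/\Q$ for which the ring of integers $\OO_K$ is locally free over its associated order. There is no restriction on the Galois group, and wild ramification at $2$ is allowed. For every such extension we then compute the class of $\OO_K$ in the locally free class group: it is the sum of the symplectic root number class and the class of an explicit lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $K/\Q$ be a finite Galois extension with group $G$. A basic problem of Galois module theory is to decide whether $\OO_K$ is free over its associated order
\[
\fA_{K/\Q}=\{\lambda\in\Q[G]:\lambda\OO_K\subseteq\OO_K\}.
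\]
In the tame case this order is $\Z[G]$ and $\OO_K$ is locally free. Taylor \cite{Ta81} proved that its class in $\Cl(\Z[G])$ is then the class $W_{K/\Q}$, of order at most $2$, defined by the Artin root numbers of the irreducible symplectic characters. In the wild case the classical results are as follows.

\begin{theorem}[Leopoldt \cite{Le}, Berg\'e \cite{Be72}, Martinet \cite{Ma72}]
The ring $\OO_K$ is free over $\fA_{K/\Q}$ if $G$ is abelian, if $G$ is dihedral of order $2p$ with $p$ prime, or if $G\cong Q_8$ and $K/\Q$ is wildly ramified.
\end{theorem}

In general even local freeness fails. Berg\'e \cite{Be79} decided when it holds for dihedral groups, and Jaulent \cite{Ja} proved it for the Frobenius groups $C_p\rtimes C_n$. Johnston \cite{Jo} proved freeness for weakly ramified extensions of local fields. Ferri \cite{Fe} solved the global problem for $A_4$, $S_4$ and $A_5$, partly by computer, and for some dihedral groups. For all of his groups $\Cl(\Z[G])$ vanishes. When it does not, examples of Cougnard \cite{Co} show that root numbers are not the only global invariants, and Wilson \cite{Wi} compared extensions having the same wild completions.

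In this article $G$ is arbitrary. We begin with the local problem. Let $L/\Q_p$ be a finite Galois extension with group $D$ and lower ramification groups $G_t$. It is \emph{weakly ramified} if $G_2=1$. It is \emph{almost-maximally ramified} if the idempotent $e_H$ preserves $\OO_L$ whenever $G_{t+1}\le H\le G_t$ for some $t\ge1$.

\begin{theorem}\label{thm:A}
For every prime $p$ the following are equivalent:
\begin{enumerate}
\item $\OO_L$ is projective over $\fA_{L/\Q_p}$;
\item $\OO_L$ is free over $\fA_{L/\Q_p}$;
\item $L/\Q_p$ is weakly ramified, or is almost-maximally ramified, or has ramification index dividing $p(p-1)$.
\end{enumerate}
\end{theorem}

Suppose that $L/\Q_p$ is wild. Put $I=G_0$, $P=G_1$ and $m=[I:P]$, and let $b$ be the least $t\geq 1$ with $G_t\ne G_{t+1}$. Let $\theta$ be the Teichm\"uller lift of the character of $I$ on $\fP_L/\fP_L^2$. The extensions in (3) fall into three \emph{types}, with the following associated orders $\fB$.
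\begin{itemize}
\item[(W)] Weak ramification, with $\fB=\Z_p[D]+p^{-1}\Z_p[D]\Tr_I$.
\item[(M)] Almost-maximal ramification, with $\fB=\Z_p[D][e_{G_t}:t\ge1]$.
\item[(J)] $|P|=p$, $m\mid p-1$ and $1<b<m$, with $\fB=\Z_p[D][\eps]$. Here $\eps\in\Q_p[I]$ is the sum of the idempotents of $1,\theta,\dots,\theta^{b-1}$.
\end{itemize}

For a number field, we apply this notation to a completion above $p$. We write $\ncl$ for the normal closure in $G$. A subgroup $H<N$ is \emph{strongly $p$-embedded} if $p$ divides $|H|$ but does not divide $|H\cap H^g|$ for any $g\in N\setminus H$.

\begin{theorem}\label{thm:B}
Let $p$ be wildly ramified in $K/\Q$. Then $\OO_{K,p}$ is projective over $\fA_{K/\Q,p}$ if and only if it is free, if and only if one of the following holds.
\begin{enumerate}
\item $p$ has type \textup{(W)}, and $I$ is normal in $G$ or strongly $p$-embedded in $\ncl(I)$.
\item $p$ has type \textup{(M)}, with the following property. Let $1=P_0<\dots<P_n=P$ be the distinct groups $G_t$ with $t\geq 1$. Then each $\ncl(P_i)/\ncl(P_{i-1})$ has a normal $p'$-subgroup of index $p$ on which no element of $P\setminus P_{i-1}$ has a non-trivial fixed point.
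\item $p$ has type \textup{(J)}, the property in \textup{(2)} holds, and $I$ has central image in $G/\ncl(P)$.
\end{enumerate}
\end{theorem}

For example, if $G$ is non-abelian and simple, then $\OO_K$ is locally free exactly when each wild prime $p$ is weakly ramified with strongly $p$-embedded inertia group. Theorem \ref{thm:B} also recovers Ferri's results on $A_4$, $S_4$ and $A_5$ without a computer.

Our main result is global. Suppose that every wild prime has one of the three types. Define a $\Z[G]$-lattice $\cM\subset\Q[G]$ by
\[
\cM_p=\begin{cases}
\Z_p[G]&\text{if $p$ is tame,}\\
\Z_p[G]\fB&\text{if $p$ has type (W) or (M),}\\
\Z_p[G]\fB\,(1-\eps+p\eps)&\text{if $p$ has type (J).}
\end{cases}
\]
It depends only on the ramification groups and the characters $\theta$ at the wild primes.

\begin{theorem}\label{thm:C}
Let $K/\Q$ be any finite Galois extension such that $\OO_K$ is locally free over $\fA_{K/\Q}$. Then
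\[
[\OO_K]=[\cM]+W_{K/\Q}\quad\text{in }\Cl(\fA_{K/\Q}).
\]
More generally, if every wild prime has one of the three types, then $\OO_K\oplus\Z[G]\cong\cM\oplus X$, where $X$ is a locally free $\Z[G]$-lattice of rank $1$ and class $W_{K/\Q}$.
\end{theorem}

Theorems \ref{thm:B} and \ref{thm:C} give a criterion for $\OO_K$ to be stably free over $\fA_{K/\Q}$, valid for every Galois number field. By Jacobinski cancellation \cite[\S51]{CR} it is a criterion for freeness whenever $\Q[G]$ satisfies the Eichler condition. We do not study cancellation in the remaining cases.

\begin{corollary}\label{cor:nil}
Let $G$ be nilpotent. Then $\OO_K$ is locally free over $\fA_{K/\Q}$ if and only if each wild prime is weakly ramified with $I$ normal in $G$, or almost-maximally ramified with $G_t$ normal in $G$ for all $t\ge1$. In that case $[\OO_K]=W_{K/\Q}$, and $\OO_K$ is free if $|G|$ is odd.
\end{corollary}

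The next corollary removes the regularity and class number hypotheses from \cite[\S5]{Fe}.

\begin{corollary}\label{cor:dih}
Let $G$ be dihedral of order $2p^n$ with $p$ prime. Then $\OO_K$ is free over $\fA_{K/\Q}$ if and only if it is locally free. For $p\ge5$ and $n\ge2$, this happens if and only if the ramification index of $p$ is not divisible by $2p$.
\end{corollary}

The term $[\cM]$ cannot be omitted. Example \ref{ex:swan} gives a field of degree $18$, with $W_{K/\Q}=0$, whose ring of integers is locally free but not free.

The proof of Theorem \ref{thm:A} uses projectivity to lift endomorphisms of $e_N\OO_L$, including Frobenius-semilinear ones, to $\OO_L$. Theorem \ref{thm:B} builds on the study of induction in \cite{Be79} and \cite[\S\S6--7]{Fe}. Theorem \ref{thm:C} follows the strategy of Fr\"ohlich and Taylor and uses their results at the tame primes. The new step is to compare resolvents with wild Gauss sums at the residue characteristic. For type (W) we use $p$-adic exponentials, as Pickett and Vinatier \cite{PV} did for certain abelian decomposition groups.

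\subsection*{Notation and conventions}
For a finite group $H$ we put $\Tr_H=\sum_{h\in H}h$ and $e_H=\Tr_H/|H|$. A subscript $p$ denotes completion. We write $k=\overline{\F}_p$, $R=W(k)$ and $F=R[1/p]$, and $\Fr$ for their Frobenius automorphism. Teichm\"uller lifts are written $[x]$. Tame includes unramified.

\section{Review of results on ramification}\label{sec:ram}

Let $L/\Q_p$ be wild. In this section and in \S\ref{sec:nec} we replace it by the totally ramified extension $LF/F$, whose group is $I=P\rtimes C$ with $C$ cyclic. Put $T=L^P=F(\varpi)$, where $\varpi^m=p$. Let $L_1$ be the fixed field of $G_{b+1}$, and put $q=[L_1:T]$.

For $T\subseteq E\subseteq E'\subseteq L$ and $n=[E':E]$, put $d(E'/E)=v_{E'}(\mathfrak D_{E'/E})-n+1$. This equals $(n-1)\ell$ if $E'/E$ is Galois with a single break $\ell$. We have
\begin{equation}\label{eq:trace}
\Tr_{E'/E}\,\fP_{E'}^a=\fP_E^{\lceil (a+d(E'/E))/n\rceil},\qquad \fP_{E'}^a\cap E=\fP_E^{\lceil a/n\rceil}.
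\end{equation}
We use the following facts about Galois $p$-extensions of a field of absolute ramification index $e$; see \cite[IV]{Se} and \cite{Wy}.
\begin{itemize}
\item The lower breaks are congruent modulo $p$.
\item An upper break of an elementary abelian extension is either less than $pe/(p-1)$ and prime to $p$, or equal to $pe/(p-1)$. In the second case the corresponding ramification group has order $p$.
\item An extension of degree $p$ with break $pe/(p-1)$ is generated by a $p$th root of a uniformiser.
\item A cyclic extension with first break $u\ge e/(p-1)$ has upper breaks $u,u+e,u+2e,\dots$.
\item In degree $p$ with break $\ell$, the valuations of the non-zero elements of trace zero are the integers $\not\equiv\ell\bmod p$.
\end{itemize}
Moreover $C$ acts on $G_t/G_{t+1}\subset k$ through $\theta^t$, so $m\mid(q-1)b$.

\begin{lemma}\label{lem:first}
Suppose that $q=p$ and $\lceil(p-1)b/p\rceil=m$. Then $b=m<p$ or $b=pm/(p-1)$. The group $P$ is cyclic, unless $b=m=p-1$ and its Frattini quotient has order $p^2$ and upper breaks $p-1,p$ over $T$.
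\end{lemma}

\begin{proof}
The integer $pm-(p-1)b$ is a multiple of $m$ in $[0,p)$. If it is non-zero, then $m<p$ and $m\le b<m+1$. Any further upper break of the Frattini quotient lies in $(b,pm/(p-1)]$.
\end{proof}

\begin{lemma}\label{lem:M}
The extension has type \textup{(M)} if and only if one of the following holds:
\begin{itemize}
\item[(M1)] $P$ is cyclic and $b=m<p$;
\item[(M2)] $P$ is cyclic and $b=pm/(p-1)$;
\item[(M3)] $p=2$, $m=1$, and $P$ is non-cyclic of order $2^n$ with lower breaks $1,3,\dots,2^n-1$.
\end{itemize}
In case \textup{(M3)} the group $G_2$ is cyclic.
\end{lemma}

\begin{proof}
Refine the ramification filtration into steps of degree $p$, with breaks $\ell_1\le\ell_2\le\cdots$. By \eqref{eq:trace}, type (M) means that $\lceil(p-1)\ell_i/p\rceil=p^{i-1}m$ for all $i$. This holds in the three cases. Conversely, it forces $q=p$, so Lemma \ref{lem:first} applies. If $P$ is not cyclic then $\ell_2\le2p-1$, whence $p=2$. The $\ell_i$ are then odd, so $\ell_i=2^i-1$. In this case $L/L_1$ has upper breaks $3,5,7,\dots$, and only the first can occur in its Frattini quotient.
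\end{proof}

\begin{lemma}\label{lem:interval}
If $2\le w\le m-1$ and $u\in(\Z/m)^\times$ stabilises $\{0,\dots,w-1\}\subset\Z/m$, then $u=1$.
\end{lemma}

\begin{proof}
In $\Z[X]/(X^m-1)$ we get $(1-X^w)(1-X^u)=(1-X)(1-X^{uw})$. Hence $X$ is one of $X^w$, $X^u$, $X^{1+uw}$, and only $X^u$ is possible.
\end{proof}

\section{Generators for extensions of the three types}\label{sec:gen}

\begin{prop}\label{prop:gen}
If $L/\Q_p$ has one of the three types, then $\OO_L$ is free over $\fB$.
\end{prop}

For type (W) this is in \cite{Jo}: the ideal $\fP_L$ is free over $\Z_p[D]$, and any generator generates $\OO_L$ over $\fB$. For the other types we construct generators, whose shape will matter in \S\ref{sec:gauss}.

Taking traces, we may replace $L$ by a large unramified extension. Then $\mu_m\subset L$, and every lift of the arithmetic Frobenius to $D$ has order equal to the residue degree $f$. Choose a lift $\varphi$ normalising $C$. Call $\beta$ an \emph{eigenvector} if $\varphi$ fixes it and $C$ acts on it by a character. This character is $\theta^v$ if $\beta$ has valuation $v$. Let $\OO_0$ be the valuation ring of $L^I$. By unramified descent, a $D$-stable $\OO_0$-lattice with an element of valuation $v$ contains an eigenvector of valuation $v$.

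Let $\xi$ generate a normal basis of $\OO_0$, and put $u=\sum_i\varphi^i(\xi)\varphi^{-i}\in\OO_0[\langle\varphi\rangle]^\times$. Write $r_H(x)=\sum_{h\in H}h(x)h^{-1}$. Our generators have the form
\begin{equation}\label{eq:alpha}
\alpha=\sum_\beta\varphi^{-k(\beta)}(\xi\beta),\qquad r_D(\alpha)=ur',\qquad r'=\sum_\beta\varphi^{-k(\beta)}r_I(\beta),
\end{equation}
where $\beta$ runs over eigenvectors that generate $\OO_{LF}$ over $R[I]$. In $R\otimes\OO_L=\Ind_I^D\OO_{LF}$ we have $u^{-1}\alpha=\sum\varphi^{-k(\beta)}\otimes\beta$. So $\alpha$ is a free generator as soon as idempotents of $R\otimes\fB$ separate these terms. If $\beta$ has valuation $v$, then $C$ acts on $\varphi^{-k}\otimes\beta$ by $\theta^{p^kv}$. We take $k(\beta)=0$ except in case (M2).

\subsection{Type (M)}
Let $T=L_0\subset\dots\subset L_n=L$ be the fixed fields of the groups $G_t$ with $t\geq1$. Put $\eps_0=e_P$ and $\eps_i=e_{\Gal(L/L_i)}-e_{\Gal(L/L_{i-1})}$. Then $\fB=\prod_i\eps_i\Z_p[D]$, and we treat each \emph{level} $i$ separately, using the valuation and the character $\theta$ of $L_i$. At level $0$, take eigenvectors of valuations $0,\dots,m-1$. For $i\ge1$, the lattice $X_i=\eps_i\OO_{LF}$ consists of the integers of $L_iF$ with trace zero in $L_{i-1}F$. Its valuations are the $v\ge0$ with $v\not\equiv b\bmod p$.

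Suppose that $\Gal(L_i/T)=\langle\sigma\rangle$ is cyclic. Then $X_i$ is free of rank $m$ over $\eps_iR[\sigma]=R[\zeta]$, and $(\sigma-1)X_i\subset\fP^b$. Exactly $m$ valuations of $X_i$ are less than $b$, so eigenvectors $\beta_v$ with these valuations form a basis. In case (M1) the valuations are $0,\dots,m-1$. In case (M2) put $t=m/(p-1)$. The valuations are then the $v\in[1,pt]$ prime to $p$, and we define $k=k(\beta_v)$ by $t<p^kv\le pt$. In both cases the numbers $p^kv$ are distinct modulo $m$.

In case (M3) with $i\ge2$, let $\sigma$ generate $\Gal(L_i/L_1)$ and take $s\in\Gal(L_i/T)\setminus\langle\sigma\rangle$. Now $X_i$ has rank $2$ over $R[\zeta]=\eps_iR[\sigma]$, and $(\sigma-1)X_i\subset\fP^3$. Let $\beta\in X_i$ be any unit. The involution of $\langle\sigma\rangle$ has break $2^i-1$ and sends $\beta$ to $-\beta$, so $\beta$ is a constant plus a uniformiser. Thus $(s-1)\beta$ has valuation $2$, and $\beta$ generates $X_i$ over $R[P]$.

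\subsection{Type (J)}
Here $\Tr_P\OO_L=\fP_T^b$, so $\hat H^{-1}(P,\OO_{LF})$ has length $b$. Choose eigenvectors as follows.
\begin{itemize}
\item For $0\le j<b$, one in $T$ of $L$-valuation $pj$, and one of trace zero and valuation $j$.
\item For $b\le j<m$, one of valuation $pj-(p-1)b$.
\end{itemize}
Their traces span $\fP_T^b$, and those of trace zero span $\hat H^{-1}$. Hence they generate $\OO_{LF}$. They are separated by $\eps$ and the idempotents of $\Z_p[C]$. This proves Proposition \ref{prop:gen}.

\section{Projectivity for Galois extensions of $\Q_p$}\label{sec:nec}

In this section $\OO_L$ is projective over $\fA_{L/\Q_p}$. By \cite[Proposition 3]{Be79} (see also \cite[\S6]{Fe}), $\OO_{LF}$ is then projective over $\fA=R\otimes(\fA_{L/\Q_p}\cap\Q_p[I])$. So is its Frobenius twist, because $\Fr$ preserves $\fA$. We write $L$ for $LF$ again.

\subsection{Stable ideals}
Let $N\le P$ be normal in $I$. Put $E=L^N$ and $J_E=e_N\OO_L$, a fractional ideal of $E$. Call a fractional ideal of $E$ \emph{stable} if it is preserved by every $I$-equivariant endomorphism of $J_E$ that is $R$-linear or $\Fr$-semilinear.

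\begin{lemma}\label{lem:lift}
Let $E\subseteq E'\subseteq E''\subseteq L$.
\begin{enumerate}
\item The ideals $\OO_E$ and $E\cap\Tr_{E''/E'}\OO_{E''}$ are stable. So is $E\cap J_{E'}$ if $E'/F$ is Galois.
\item Let $E'/F$ be Galois. Every indecomposable summand of $J_{E'}$ has a unique maximal $\fA$-submodule, and its image in $J_E$ is zero or an indecomposable summand.
\end{enumerate}
\end{lemma}

\begin{proof}
By projectivity the endomorphisms lift to $\OO_L$, and the lifts commute with $\Q_p[I]$. This gives (1). An indecomposable projective $\fA$-module has a unique maximal submodule, as do its non-zero quotients. This gives (2).
\end{proof}

\begin{lemma}\label{lem:tame}
Suppose that $m\nmid p-1$. For $T\subseteq E'\subseteq E''\subseteq L$, the integer $w=\lceil d(E''/E')/[E'':T]\rceil$ is congruent to $0$ or $1$ modulo $m$.
\end{lemma}

\begin{proof}
Both $\OO_T$ and $\fP_T^w$ are stable. The lattice $J_T\cong R[C]$ has a semilinear automorphism, which induces one of $\OO_T/\fP_T^w$. Hence the multiset $\{0,\dots,w-1\}$ modulo $m$ is stable under multiplication by $p$. Apply Lemma \ref{lem:interval}.
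\end{proof}

Write $J_E=\fP_E^a$, $n=[E:T]$, $e=nm$ and $d=d(E/T)$. Let $e_j\in F[I]$ be the idempotent of the character by which $I$ acts on $\varpi^j$. By \eqref{eq:trace},
\begin{equation}\label{eq:split}
e_j\fP_E^x\subseteq\fP_E^x\iff [x,x+d)\text{ contains at least $\log_pn$ integers }\equiv nj\bmod e.
\end{equation}
If $e_j$ preserves $J_E$, then it preserves every stable ideal.

View $\Z/e$ as a circle. Two exponents $a\le a'\le a+e$ divide it into the \emph{arcs} $[a,a')$ and $[a',a+e)$. Call $\Gamma_j=[nj-d,nj]$ the $j$th \emph{chain}. We say that $x$ \emph{cuts} $\Gamma_j$ if $x\in(nj-d,nj]$ modulo $e$. When $n=p$, this means that $e_j$ preserves $\fP_E^x$. In that case a chain cut by $a$ is cut by the exponent of every stable ideal.

\begin{lemma}\label{lem:arc}
Let $\fP_E^{a'}$ be stable. If one of the two arcs contains $\Gamma_j$, then the other contains no integer congruent to $nj$ modulo $m$. In particular, the other arc has length less than $m$.
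\end{lemma}

\begin{proof}
Put $J=J_E$, $J'=\fP_E^{a'}$ and $V=P/N$. Let $\pi$ be a uniformiser on which $C$ acts by a character. Translate $j$ so that $\Gamma_j\subset[a,a+e)$, and put $x=\pi^{nj-d}$. Then $\Tr_Vx$ has valuation $nj$, so it is not in $pJ$. As $\Tr_V$ spans the socle of $k[V]$, the module $R[V]x$ is free and pure in $J$. Let $J^\psi$ be the $C$-eigenspace containing $x$. For $y_0\in J^\psi$ and a functional $z:J\to R$ vanishing on the other eigenspaces, the map
\[
y\longmapsto\sum_{g\in V}z(g^{-1}y)\,gy_0
\]
is an $R[I]$-endomorphism of $J$. Suppose that the other arc contains $v\equiv nj\bmod m$, so that $\pi^v\in J^\psi$.

If $\Gamma_j\subset[a',a+e)$, take $y_0=\pi^v$ and $z(gx)=\delta_{g,1}$. Then $x\in J'$ maps to $\pi^v\notin J'$. If $\Gamma_j\subset[a,a')$, take $y_0=x$ and $z(\pi^v)=1$. Then $\pi^v\in J'$ maps to $\lambda x$ with $\lambda\notin pR[V]$. So $\Tr_Vx\in J'$, although $nj<a'$. Both cases are impossible.
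\end{proof}

\subsection{The first layer}
In this subsection $E=L_1$ and $V=\Gal(E/T)$.

\begin{lemma}\label{lem:scalar}
Suppose that $q>p$, $b\le m$ and $m\mid(p-1)b$. Then $b=1$, and $J_{E^H}$ is free over $R[V/H]$ for each $H<V$ of index $p$. Every indecomposable summand of $J_E$ has non-zero $V$-invariants.
\end{lemma}

\begin{proof}
The group $C$ acts on $V$ by scalars in $\F_p$, so each $E^H/F$ is Galois. The ideals $J_{E^H}$ have a common exponent $a_1$. Suppose that $e_j$ preserves them, and let $X$ be the summand in a decomposition of $J_E$ into indecomposables with $e_jX\ne0$. Lemma \ref{lem:lift}(2) gives $e_HX=e_jX$ for all $H$. Every character of $V$ is trivial on some $H$, so $X=e_jX$ and $e_j$ preserves $J_E$. This contradicts \eqref{eq:split}, since $d=(q-1)b<e$.

Thus $[a_1,a_1+(p-1)b)$ contains no multiple of $p$. So $b=1$ and $J_{E^H}$ is cohomologically trivial. Each summand of $J_E$ maps onto a non-zero summand of some $J_{E^H}$, and therefore has invariants.
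\end{proof}

If $b=1$, then $\fP_E/\fP_E^{1+q}$ is free over $k[V]$ on any uniformiser $\pi$ (see \cite{Jo}). For $0\le j\le q$, let $\fa_j\subseteq k[V]$ be the ideal corresponding to $\fP_E^{1+j}$.

\begin{lemma}\label{lem:irr}
If $b=1$, $q>p$ and $2\le j\le q-2$, then $\fa_j$ is not defined over $\F_p$.
\end{lemma}

\begin{proof}
By trace duality, $\fa_{q-j}$ is the image of the annihilator of $\fa_j$ under $g\mapsto g^{-1}$. So assume that $j\le q/2$. Put $r=q/p$ and write $V=V'\times\langle s\rangle$. The module $\fP/\fP^{1+r}$ is free of rank $1$ over $k[V']$, so it is killed by some $t\in s+k[V']$. Multiplication by $\pi^{ir}$ identifies it equivariantly with $\fP^{1+ir}/\fP^{1+(i+1)r}$. Counting dimensions gives $\fa_{ir}=(t^i)$, and then $\fa_{ir+i'}=t^i\fa_{i'}$ for $0\le i'<r$.

In degrees less than $p$, the graded ring of $k[V]$ agrees with the symmetric algebra of $k\otimes V$. The injection $V\to k$ given by $g\mapsto(g\pi-\pi)/\pi^2$ defines a hyperplane $Z\subset k\otimes V$ with no non-zero $\F_p$-rational vector. The linear part of every element of $\fa_2$ lies in $Z$. This applies to the linear part $\bar t\ne0$ of $t$.

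Write $j=ir+i'$. If $i=0$, the linear parts of $\fa_j$ form a non-zero subspace of $Z$, which is not rational. If $i\ge1$, the initial forms of least degree in $\fa_j$ have degree $i$ or $i+1$, according as $i'=0$ or not. This degree is less than $p$. Their greatest common divisor is a positive power of $\bar t$, which spans a line that is not rational.
\end{proof}

\begin{prop}\label{prop:weak}
If $b=1$ and $q>p$, then $L=L_1$.
\end{prop}

\begin{proof}
Otherwise choose $E'\subseteq L$, Galois over $T$ and of degree $p$ over $E$. Its break $\ell$ over $E$ satisfies $\ell>1$ and $\ell\equiv1\bmod p$. The ideal $\Tr_{E'/E}\OO_{E'}=\fP_E^h$ is stable, where $h=1+(p-1)(\ell-1)/p\le e$.

We claim that $\ell\le q$ or $\ell\equiv1\bmod q$. Descend to a finite residue field. A character of $E^\times$ defining $E'$ is $V$-invariant and non-trivial on $U^\ell/U^{\ell+1}$. Suppose that $q<\ell_0<\ell<\ell_0+q$ with $\ell_0\equiv1\bmod q$. Then $U^{\ell_0}/U^{\ell+1}\cong\fP^{\ell_0}/\fP^{\ell+1}$ is cyclic over the residue group algebra of $V$. So $U^\ell/U^{\ell+1}$ lies in its augmentation submodule, on which the character vanishes. This proves the claim.

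\emph{Suppose that $m\nmid p-1$.} Then $3\le m<q$. Lemma \ref{lem:tame} for $E'/T$ gives $1+\lceil(h-1)/q\rceil\ge m$, so $h-1>q(m-2)$. By the claim $p\mid h-1$, so $h<e$. The $m$ chains partition the circle. Hence for any stable exponent some chain lies in an arc, and one arc has length less than $m$.

Take $a\in[0,e)$ and apply this to $\OO_E$. If $[a,e)$ is the short arc, then $\Gamma_{m-1}=[e-2q+1,e-q]$ lies in the other arc. This contradicts Lemma \ref{lem:arc}, since $e-1\equiv q(m-1)\bmod m$. So $a<m$. Now apply it to $\fP_E^h$. The arc $[a,h)$ has length at least $m$, so $[h,a+e)$ is short. It contains $e-1$, while $\Gamma_{m-1}\subset[a,h)$. This is the same contradiction.

\emph{Suppose that $m\mid p-1$.} Let $\pi$ be a uniformiser on which $C$ acts by a character. For $0\le j<m$, let $x_j$ be the element of $p^\Z\varpi^j\pi$ lying in $J_E\setminus pJ_E$, and put $x=\sum x_j$. Then $\fA x$ maps onto $e_PJ_E$. By Lemmas \ref{lem:lift}(2) and \ref{lem:scalar}, $\fA x=J_E$. The semilinear automorphism $\lambda x\mapsto\Fr(\lambda)x$ fixes each $x_j$ and preserves $\fP_E^h$. Lemma \ref{lem:irr} now gives $h-1\equiv0,\pm1\bmod q$.

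If $\ell>q$, then $q/p$ divides $h-1$, so $q$ does. Then $h>(p-1)q\ge e$, which is false. Hence $\ell\le q$ and $1\le h-1\le q-2$. So $h=2$, which gives $p=2$, $m=1$ and $\ell=3$, for every choice of $E'$.

Let $\chi$ be an irreducible character of $\Gal(E'/F)$ not factoring through $V$. Its Swan conductor $\chi(1)(1+2/q)$ is an integer, and $\chi(1)^2\le q$. So $q=4$ and $E'/F$ is non-abelian. As $E'$ was arbitrary, $|P^{\mathrm{ab}}|=4$. By Taussky's theorem, $P\cong Q_8$ or $P$ has a dihedral quotient of order $8$. Such a quotient would contain a four-group with upper breaks $1,2$ over a field of absolute ramification index $2$, which is impossible. So $L=E'$ and $J_E=\frac12\fP_E^2$. But then $J_{E^H}$ has even exponent, contrary to Lemma \ref{lem:scalar}.
\end{proof}

\begin{prop}\label{prop:J}
If $m\mid p-1$, $q=p$ and $b<m$, then $L=L_1$.
\end{prop}

\begin{proof}
Otherwise choose $E'$ as before. Whether $E'/T$ is cyclic or not, its second upper break is at most $b+m$. So $b+p\le\ell\le b+pm$, and the stable ideal $\Tr_{E'/E}\OO_{E'}$ has exponent $h$ with $b+p-1\le h<e$.

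An exponent cuts at most $b$ chains, and $0$ cuts exactly $\Gamma_0,\dots,\Gamma_{b-1}$. Take $a\in[0,e)$. It cuts neither $\Gamma_{m-1}$ nor $\Gamma_b=[b,pb]$. Since $[a,e)$ contains $e-1$, Lemma \ref{lem:arc} shows that $\Gamma_{m-1}\subset[a,e)$. Hence $a<m$, and so $a\le b$.

The arc $[a,h)$ therefore has length at least $m$. Some chain is not cut by $h$, hence not by $a$, so $[h,a+e)$ has length less than $m$. It contains $e-1$, while $\Gamma_{m-1}\subset[b,e-p]\subset[a,h)$. This contradicts Lemma \ref{lem:arc}.
\end{proof}

\subsection{The non-cyclic case of Lemma \ref{lem:first}}

\begin{prop}\label{prop:two}
If $q=p$, $b=m=p-1$ and $P$ is not cyclic, then \textup{(M3)} holds.
\end{prop}

\begin{proof}
Put $E=L_1$. The fixed field of the Frattini subgroup is $E_2=EE_1$, where $E_1/F$ is Galois and $E_1/T$ has break $p$. The breaks of $E_2/E$ and $E_2/E_1$ are $2p-1$ and $p-1$. Put $e=p(p-1)$, and let $a,a_1,a_2$ be the exponents of $J_E,J_{E_1},J_{E_2}$. The stable ideals $J_{E_2}\cap E$ and $J_{E_2}\cap E_1$ both have exponent $a'=\lceil a_2/p\rceil$, and
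\[
a=\lceil(a_2-(p-1)^3)/p\rceil,\qquad a_1=\lceil(a_2+(p-1)^2)/p\rceil-e.
\]

\emph{Suppose that $p$ is odd.} In $E$, the exponents that do not cut $\Gamma_j$ are those in $(pj,pj+p-1]$ modulo $e$. If $p\nmid a'$, then $a$ and $a'$ lie in the same such interval. This is impossible, since $a'-a$ is $(p-1)(p-2)$ or one more. So $p\mid a'$. It follows that $a_1\equiv-1\bmod p$ if $p^2\mid a_2$, and $a_1\equiv-2\bmod p$ otherwise.

Write $E_1=T(\pi)$, where $\pi$ is a uniformiser, $\pi^p\in T$, and $C$ acts on $\pi$ by a character. Then $J_{E_1}=\bigoplus_{a_1\le i<a_1+p}\OO_T\pi^i$, and $\OO_T\pi^i=R[P]\pi^i$ for $p\nmid i$. Suppose that $a_1\not\equiv0,1\bmod p$. Then $\pi^{a_1+p-1}\mapsto\pi^{a_1}$ defines an $R[I]$-isomorphism between two summands, lowering valuations by $p-1$. It does not preserve $\fP_{E_1}^{a'}$. So $a_1\equiv0,1\bmod p$. This leaves only $p=3$, with $3\mid a$, $a_1\equiv1\bmod3$ and $a'=a_1+5$.

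In this case $J_E$ and $J_{E_1}$ are preserved by both idempotents $e_j$. Exactly one simple constituent $S$ of $E_2$ occurs in neither $E$ nor $E_1$; it has dimension $4$ and multiplicity $2$. By Lemma \ref{lem:lift}(2), a decomposition of $J_{E_2}$ has four indecomposable summands $X_0,X_1,Y_0,Y_1$ whose images in $J_{E_1}$ have ranks $1,1,2,2$. The $X_j$ also have images of rank $1$ in $J_E$. If neither involves $S$, then both $e_j$ preserve $J_{E_2}$. This contradicts \eqref{eq:split}, since $d(E_2/T)=22$.

Suppose that $Y_j$ does not involve $S$, and let $\sigma$ generate $\Gal(E_2/E)$. Then $\sigma-1$ maps the image of $Y_j$ in $J_{E_1}$ into $J_{E_2}\cap E_1=\fP_{E_1}^{a_1+5}$. But that image contains an element of valuation $a_1$ or $a_1+1$, and $\sigma-1$ raises its valuation by exactly $3$. So three of the summands involve $S$, which is absurd.

\emph{Suppose that $p=2$.} We first show that $a$ is even. If not, $J_E$ is indecomposable. Let $X$ be the indecomposable summand of $J_{E_2}$ involving the trivial character. The two quadratic subfields other than $E$ have break $2$, so the images of $X$ in them have rank $1$. Hence $X=J_E\subset J_{E_2}$, which gives $a_2\equiv2\bmod4$. Write $E_1=F(\pi)$ with $\pi^2$ a uniformiser of $F$. Up to a power of $2$, we have $J_{E_2}=\fP_E\oplus\pi\OO_E$. This is preserved by the idempotent of the quadratic character of $E_1$. But $\OO_{E_2}\cap\pi E=\pi\fP_E^{-1}$ is not, contradicting the stability of $\OO_{E_2}$.

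We now ascend a chief series of $P$. Suppose that $E'\supseteq E$ is Galois of degree $n=2^i$ over $F$, has lower breaks $1,3,\dots,n-1$, and satisfies $J_{E'}\in2^\Z\OO_{E'}$. Then $d(E'/F)=(i-1)n+1$. By \eqref{eq:split}, $e_P$ preserves $\fP_{E'}^x$ exactly when $n\mid x$. So every stable exponent is divisible by $n$.

Let $E''/E'$ be the next step, with odd break $\ell<2n$. Then $(\ell+1)/2$ is a stable exponent, so $\ell=2n-1$. If $J_{E''}$ has exponent $x$, then $J_{E'}$ and $J_{E''}\cap E'$ have exponents $\lceil(x-1)/2\rceil$ and $\lceil x/2\rceil$. Both are divisible by $n$, so $2n\mid x$. The induction continues up to $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The tame case is Noether's theorem. A wild extension with $|I|$ dividing $p(p-1)$ has type (W), (J) or (M), according as $b=1$, $1<b<m$ or $b\ge m$. By Proposition \ref{prop:gen}, it remains to show that (1) implies (3).

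Suppose that $m\mid p-1$. If $q>p$ then $b\le m$, and Lemma \ref{lem:scalar} and Proposition \ref{prop:weak} give type (W). If $q=p$ and $b<m$, use Proposition \ref{prop:J}. If $q=p$ and $b\ge m$, then Lemmas \ref{lem:first} and \ref{lem:M} and Proposition \ref{prop:two} give type (M).

Suppose that $m\nmid p-1$. By Lemma \ref{lem:tame}, $\lceil(p-1)b/p\rceil$ is $1$ or $m$. In the first case $b=1$ and $q>p$, and Proposition \ref{prop:weak} applies. In the second case it suffices to show that $q=p$. Otherwise, Lemma \ref{lem:tame} applied to a second step of degree $p$ in $L_1$ gives $\lceil(p-1)b/p^2\rceil=1$. Hence $m\le p$, so $m<p-1$ and $b=m$. This contradicts Lemma \ref{lem:scalar}.
\end{proof}

\section{Induction of lattices and local freeness}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $\Lambda=\Z_p[G]$ and $\fA=\fA_{K/\Q,p}$. If $\OO_{K,p}=\Ind_D^G\OO_L$ is projective over $\fA$, then $\OO_L$ is projective over its associated order \cite[Proposition 2]{Be79}. So we may assume that $p$ has one of the three types, and $\OO_{K,p}\cong X:=\Lambda\fB$. Then $\fA=\bigcap_ggXg^{-1}$ by \cite[\S1.3]{Be79}. To prove that $X$ is free, it suffices to show that it is $\Lambda$-isomorphic to an order containing $\Lambda$.

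\emph{Type \textup{(W)}.} Put $N=\ncl(I)$. By \cite[Theorem 7.1]{Fe}, $X$ and $\fA$ are induced from
\[
X_N=\Z_p[N]+p^{-1}\Z_p[N]\Tr_I\quad\text{and}\quad\fA_N=\Z_p[N]+p^{-1}\Z_p\Tr_N.
\]
Condition (1) says that every subgroup $Z\le N$ of order $p$ fixes exactly one point of $N/I$.

If $X$ is projective over $\fA$, then $X_N$ is projective over $\fA_N$. The group $\hat H^0(Z,\fA_N)\cong\F_p$ is generated by $p^{-1}\Tr_N$. It therefore comes from the one indecomposable summand of $\fA_N$ with non-zero invariants, and this summand occurs once in $X_N$. So $\hat H^0(Z,\F_p[N/I])\cong\hat H^0(Z,X_N)$ has dimension $1$, as required.

Conversely, (1) makes $X_N/\fA_N$ a projective $\F_p[N]$-module, say $Y/pY$ with $Y$ projective over $\Z_p[N]$. Pulling back gives extensions of $Y$ by $\fA_N$ and of $X_N$ by $Y$ with the same middle term. Both split, since projective $\Z_p[N]$-lattices are injective among lattices. Hence $X_N\cong\fA_N$ by Krull--Schmidt.

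\emph{Types \textup{(M)} and \textup{(J)}: necessity.} Put $N=\ncl(P_1)$. The coefficients of an element of $\fA$ are constant modulo $\Z_p$ on the cosets of every conjugate of $P_1$. Thus $(1-e_N)\fA=(1-e_N)\Lambda$. Let $c=1$ in type (M). In type (J), let $c\in\Z_p[C]$ be the idempotent of $1$ or of $\theta$.

Suppose that $X$ is projective. Its summand $\Lambda(1-e_{P_1})c\cong\Lambda c/\Lambda\Tr_{P_1}c$ is then projective over $\Lambda/\Lambda\Tr_N$. By Schanuel's lemma, the restriction of $\Lambda\Tr_{P_1}c$ to $N$ is a sum of trivial and projective lattices. In type (J), this applies to the non-projective lattice $\Ind_{I\cap N}^N\theta$. So $\theta$ is trivial on $I\cap N$, and $I\cap N=P$. In both types we conclude that $\Z_p[N/P_1]$ is the sum of $\Z_p$ and a projective lattice. Hence $P_1$ is a self-normalising Sylow subgroup of $N$. By Burnside's theorem, $N=Q\rtimes P_1$ with $Q$ a $p'$-group.

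Now $e_Q$ is a central idempotent of $\Lambda$, and $(1-e_Q)X$ is projective over $\Lambda$. In type (M), its restriction to $QP$ has the summand $(1-e_Q)\Z_p[QP/P]$. The character of this summand at $g\in P\setminus\{1\}$ is $|C_Q(g)|-1$, and must vanish. The lattice $e_NX$ is projective over $e_N\fA$ and has the same shape as $X$, for $P/P_1\le G/N$. So (2) follows by induction on $n$.

In type (J), put $\bar G=G/N$. Endomorphisms of $e_NX=\Z_p[\bar G]$ lift to $X$, so they preserve $X^N=p\Z_p[\bar G]+\Z_p[\bar G]\bar\eps$. Thus $\F_p[\bar G]\bar\eps$ is a two-sided ideal. As group algebras are symmetric, $\bar\eps$ is central modulo $p$, and hence in $\Z_p[\bar G]$. Its coefficient at a generator of $C$ is non-zero, so the image of $C$ is normal in $\bar G$. It is central by Lemma \ref{lem:interval}.

\emph{Sufficiency.} Under (2) or (3), all blocks of $(1-e_Q)\Z_p[QP]$ have defect zero. Since $X$ is relatively $P$-projective, $(1-e_Q)X$ is projective over $\Lambda$. It has the same character as $(1-e_Q)\Lambda$, so the two are isomorphic. In type (M) we have $e_QX=(e_Q-e_N)\Lambda\oplus e_NX$, and we conclude by induction. In type (J) the idempotent $e_Q\eps$ is central, so $e_QX$ is a ring.
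\end{proof}

\section{Resolvents and Gauss sums at a wild prime}\label{sec:gauss}

\subsection{Review of Gauss sums}\label{sec:review}
We consider multiplicative functions on the characters of $D$, transported to $\overline\Q_\ell$ by fixed embeddings. Put $\Det(x)(\chi)=\det\chi(x)$ and $(\alpha|\cdot)=\Det(r_D(\alpha))$. Such a function is \emph{equivariant} if it commutes with $\Gal(\overline\Q_\ell/\Q_\ell)$, and \emph{inertially equivariant} if it commutes with the inertia subgroup. Let $\cU_\ell$ be the union of the groups $\Det(\OO[D]^\times)$ over the valuation rings $\OO$ of finite tame extensions of $\Q_\ell$.

Let $\tau(\chi)$ be the local Galois Gauss sum of \cite{Fr,Ma77}, divided by $\det(-\varphi\mid\chi^I)$. It is inductive in degree zero. Let $\psi_E$ be the standard additive character of a $p$-adic field $E$, and let uniformisers correspond to arithmetic Frobenius elements. If $\mu$ is a character of $E^\times$ and $a\geq1$ is minimal with $\mu(U^a)=1$, then
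\[
\tau(\mu)=\sum_{x\in U/U^a}\mu(x/c)\psi_E(x/c),\qquad c\OO_E=\fP_E^a\mathfrak D_{E/\Q_p}.
\]
We use the following standard properties \cite{Ma77,Tate}.
\begin{itemize}
\item[(G1)] For unramified $\eta$, we have $\tau(\chi\eta)=\eta(\varphi)^{-\chi(1)-\mathrm{sw}(\chi)}\tau(\chi)$, where $\mathrm{sw}$ is the Swan conductor.
\item[(G2)] An element $\omega\in\Gal(\overline\Q_p/\Q_p)$ multiplies the function $\tau$ by $\Det(\omega')$, where $\omega'$ is an inertia element acting on $\mu_{p^\infty}$ as $\omega$ does. It multiplies $(\alpha|\cdot)$ by $\Det(\omega)$.
\item[(G3)] If $a\ge2$, then $\tau(\mu)/|\OO_E/\fP_E^a|^{1/2}$ is a root of unity. Choose $c$ with $\mu(1+x)=\psi_E(-x/c)$ for $v_E(x)\ge a/2$. Then $\tau(\mu\nu)=\nu(c)^{-1}\tau(\mu)$ whenever $\nu$ has conductor exponent at most $a/2$.
\end{itemize}
We also use three deeper results.
\begin{itemize}
\item[(T1)] An equivariant element of $\cU_\ell$ lies in $\Det(\Z_\ell[D]^\times)$. This is Taylor's fixed point theorem, valid for every finite group \cite{Ta81,Fr}.
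\item[(T2)] If $L/\Q_p$ is tame and $\OO_L=\Z_p[D]\alpha$, then $(\alpha|\cdot)/\tau\in\cU_p$ \cite{Ta81}, \cite[Theorem 31]{Fr}.
\item[(T3)] For arbitrary $L/\Q_p$ and $\ell\ne p$, we have $\tau\in\cU_\ell$. In the wild case this is due to Holland and Wilson \cite[\S3]{HW}; see also \cite{Ka}.
\end{itemize}

Let $\cN_p$ be the group of determinants of automorphisms of finitely generated projective $\Z[1/p][D]$-modules. Its elements are reduced norms from $\Q[D]$, and they lie in $\Det(\Z_\ell[D]^\times)$ for all $\ell\ne p$.

\begin{theorem}\label{thm:local}
Suppose that $L/\Q_p$ has one of the three types and that $\OO_L=\fB\alpha$. Put $\eps=0$ in types \textup{(W)} and \textup{(M)}. Then
\[
(\alpha|\cdot)/\tau\ \in\ \Det(1-\eps+p\eps)\cdot\cU_p\cdot\cN_p\cdot\Det(\fB^\times).
\]
\end{theorem}

The assertion does not depend on $\alpha$, and we may enlarge $L$ as in \S\ref{sec:gen}. Since (T1) concerns group rings, we first prove a substitute that applies to $\fB$.

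\begin{lemma}\label{lem:descent}
Let $\Lambda$ be a $\Z_p$-order in a semisimple algebra, $B$ a reduced commutative $\Z_p$-subalgebra, and $\Gamma\le\Lambda^\times$ a finite group normalising $B$. Suppose that every irreducible character of $\Lambda$ restricts to $B$ as the sum over one $\Gamma$-orbit of characters.
\begin{enumerate}
\item Let $h$ be inertially equivariant, with $h(\chi)$ depending only on $\chi|_B$. Then $h=\Det(y)$ for some $y\in(F\otimes B)^\times$. If $B$ is a maximal order and $h$ has unit values, we may take $y\in(R\otimes B)^\times$.
\item If $B$ is maximal or $\Gamma$ is cyclic, then every equivariant element of $\Det((R\otimes B)^\times)$ lies in $\Det(\Lambda^\times)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a field factor of $F\otimes B$, the map $\Det$ is the norm to the fixed field of its stabiliser. As $k$ is algebraically closed, this norm is surjective, also on units, and the multiplicative group is cohomologically trivial \cite[V, X]{Se}. This gives (1).

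For (2), let $\Det(y)$ be equivariant and put $w=y^{-1}\Fr(y)$, so that $\Det(w)=1$. Then $w$ is a product of units $c$ of $R\otimes B$ of the form $x^{-1}gxg^{-1}$, with $g\in\Gamma$ and $x\in(F\otimes B)^\times$. For cyclic $\Gamma$ this is Hilbert's Theorem 90. For maximal $B$, first use units $x$ to move $w$ into one factor from each $\Gamma$-orbit, and then use the vanishing of $\hat H^{-1}$.

Since $cg=x^{-1}gx$, the elements
\[
(1-[t]+[t]cg)(1-[t]+[t]g)^{-1}
\]
have trivial determinant. They are units of $R\otimes\Lambda$ for all but finitely many $t\in k$, and they equal $1$ at $t=0$ and $c$ at $t=1$. Regard $(R\otimes\Lambda/p^n)^\times$ as a perfect algebraic group over $\F_p$. These curves and their Frobenius conjugates generate a closed connected $\Fr$-stable subgroup containing $w$. Each of its elements lifts to a unit of trivial determinant. By Lang's theorem, $w\equiv s^{-1}\Fr(s)\bmod p^n$ for such a lift $s$. Then $ys^{-1}$ is congruent modulo $p^n$ to an element of $\Lambda^\times$. So $\Det(y)$ lies in the closure of the compact group $\Det(\Lambda^\times)$.
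\end{proof}

\subsection{Types (M) and (J)}
Take $\alpha$ as in \eqref{eq:alpha}, and put $\Phi'=\Det(r')/\tau$. By (G2), $\Phi'$ is inertially equivariant, and Frobenius multiplies it by $\Det(g)$ for some $g\in I$. An unramified resolvent gives a unit $u'\in\Z_p^{\mathrm{nr}}[\langle g\rangle]$ with $\Fr(u')=u'g$. So $\Phi=\Phi'/\Det(u')$ is equivariant, and it is congruent to $(\alpha|\cdot)/\tau$ modulo $\cU_p$.

In type (M) we may treat each level separately. At level $0$, (T1) and (T2) show that $\Phi\in\cN_p\Det(\eps_0\Z_p[D]^\times)$.

\emph{Unramified twists.} Let $\chi$ be irreducible of level $i\ge1$. In cases (M1) and (M3), we have $\mathrm{sw}(\chi)=i\chi(1)$, and $r'$ is supported on $I$. In case (M2), $\mathrm{sw}(\chi)=(i+\frac1{p-1})\chi(1)$. There the multiplicity $n_w$ of $\theta^w$ in $\chi|_C$ depends only on $w$ modulo $t$, and $n_{pw}=n_w$. So twisting by $\eta$ divides $\Det(r')(\chi)$ by $\eta(\varphi)$ raised to the power
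\[
\sum_vk(\beta_v)n_v=\sum_{w=1}^tn_w=\frac{\chi(1)}{p-1}.
\]
By (G1), in all three cases $\Phi\,\Det(\varphi)^{-i-1}$ is invariant under unramified twists. As $D/I$ is cyclic, it depends only on $\chi|_I$.

\emph{Valuations.} Consider a level $i\geq1$ with $\Gal(L_i/T)=\langle\sigma\rangle$ cyclic, or the wild characters in type (J). Passing to the quotient, assume that $P=\langle\sigma\rangle$, and let $v(p)=1$. Put $t=\gcd(b,m)$, let $C_t\le C$ have order $t$, and put $H=P\times C_t$. Then $\chi|_H$ is the sum over one $D$-orbit, and it determines $\chi|_I$.

\begin{lemma}\label{lem:val}
The number $v(\Phi(\chi))/\chi(1)$ is the same for all these $\chi$.
\end{lemma}

\begin{proof}
Each $\chi$ is induced from a wild character of a tame extension. By (G3), $v(\tau(\chi))$ is half the conductor exponent, so it is proportional to $\chi(1)$. The constituents of $\Ind_H^D\lambda$ are unramified twists of one another. It therefore suffices to show that $v((\alpha|\Ind_H^D\lambda))$ is independent of $\lambda$.

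Let $X$ be $X_i$, or $(1-e_P)\OO_{LF}$ in type (J), and let $X^j$ be its $\theta^j$-eigenspace for $C_t$. For an $R[\zeta]$-lattice $Y$ spanning $FX^j$, with basis $(y_a)$, put
\[
\Delta(Y)=v\Big(\det\Big(\sum_{g\in P}\lambda(g)\,c(g^{-1}y_a)\Big)_{a,\ c\in C/C_t}\Big).
\]
Decomposing $R\otimes L$ into its $f$ factors gives $v((\alpha|\Ind_H^D\lambda))=\sum_{k<f}\Delta(X^{jp^k})$, where $\lambda|_{C_t}=\theta^j$.

Let $\mathrm{vol}(Y)$ be the sum of the valuations $v$ of an $R$-basis of $Y$ whose valuations are distinct modulo $\Z$. The number $[R[\zeta]:R]\Delta(Y)-\mathrm{vol}(Y)$ is unchanged on passing to a full sublattice or multiplying by $\varpi$. So it is independent of $Y$ and $j$.

The $L$-valuations of the trace-zero integers in $X^j$ are the $w\ge0$ with $w\equiv j\bmod t$, with one class modulo $pt$ removed. For $0\le j<t$, the least member of that class is $b_0+pj'$. Here $b_0$ is the least residue of $b$ modulo $p$, which is divisible by $t$, and $0\le j'<t$ satisfies $pj'\equiv j\bmod t$. So the volume of this lattice is a constant plus $(j-j')/t$. Its colength in $X^j$ is $0$ in type (M), and $(m-b)/t$ in type (J). The terms $j-j'$ sum to zero over an orbit of multiplication by $p$.
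\end{proof}

\emph{Cyclic levels.} Apply Lemma \ref{lem:descent} with $\Lambda=\eps_i\Z_p[D]$, the maximal order $B=\eps_i\Z_p[H]$, and $\Gamma$ the image of $D$. By part (1), evaluated at a character trivial on $C_t$, the constant of Lemma \ref{lem:val} lies in $v(1-\zeta)\Z$. So $\Phi\,\Det(\varphi)^{-i-1}$ has unit values after division by a power of $\Det((1-\sigma)\eps_i+1-\eps_i)\in\cN_p$. By both parts of the lemma, the quotient lies in $\Det(\Lambda^\times)$.

\emph{Non-abelian levels in case \textup{(M3)}.} The same argument applies with $H=\langle\sigma\rangle$. Lemma \ref{lem:val} is not needed, since the characters of $B=\Z_2[\zeta]$ are conjugate over $F$.

\emph{Abelian non-cyclic levels in case \textup{(M3)}.} Here we may assume that $P=\langle\sigma\rangle\times\langle s\rangle$ with $s^2=1$. Put $B=\Z_2[\zeta][s]$ and $h=\Phi'\Det(\varphi)^{-i-1}$. By Lemma \ref{lem:descent}(2) with $\Gamma=\langle\varphi\rangle$, it suffices to show that
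\begin{equation}\label{eq:goal}
h\in\Det(1-\sigma)^\Z\,\Det((R\otimes B)^\times).
\end{equation}
If $i=2$, then $\beta\pm s\beta$ both have valuation $\frac12$, and the Gauss sums have valuation $\frac32\chi(1)$. So $\Phi\,\Det(\varphi)^{-3}$ is a power of $\Det(2)$ times a function with values in $\Z_2^\times$. Since $B^\times=\Z_2^\times\times\Z_2^\times$, this gives \eqref{eq:goal}.

Let $i\ge3$. The field $L_1F$ has break $1$ and is Galois over $\Q_2$, so it is $F(\iota)$ with $\iota^2=-1$. We may assume that $\iota\in L$. Let $\sgn$ be the character of $\Q_2(\iota)$, and let $\sigma'\in\langle\sigma\rangle$ have order $4$. Write $\varphi\sigma'\varphi^{-1}=\sigma'^\delta$ with $\delta=\pm1$. We choose $\varphi$ with $\varphi\iota=\iota^\delta$; one choice serves for all such levels.

The field $L_i$ has a $\varphi$-fixed Kummer generator $\beta$ over the fixed field of $\sigma'$, with $\sigma'\beta=\iota\beta$. The product $\beta\,s(\beta)$ is fixed by $\langle\sigma',s\rangle$, so the valuation of $\beta$ is divisible by $4$. We may therefore scale $\beta$ to be a unit, and use it as the generator in \S\ref{sec:gen}. For a character $\lambda$ of $P$ faithful on $\langle\sigma\rangle$, put $r(\lambda)=\lambda(r_P(\beta))$. Only one coset of $\langle\sigma\rangle$ contributes to this sum, so
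\[
r(\lambda\,\sgn)=r(\lambda)\lambda(\sigma')/\iota=\pm r(\lambda).
\]

The degree $n=\chi(1)$ is the same power of $2$ for all $\chi$ of this level. Write $\chi=\Ind\,\mu$, where $\mu$ is a character of the unramified field of degree $n$. By (G3), $\tau(\chi\,\sgn)=\sgn(Nc_0)\tau(\chi)$, where $c=2^{i+1}c_0$, $N$ is the norm to $\Q_2$, and $\varphi(c_0)\equiv\delta c_0\bmod4$. If $n$ is even, then $Nc_0\equiv\delta^{n/2}\bmod4$. The product of the signs $\lambda(\sigma')/\iota$ over the constituents of $\chi|_P$ is also $\delta^{n/2}$. Hence $h(\chi\,\sgn)=h(\chi)$. If $n=1$, the same holds after multiplying $h$ by $\Det(s)$ if necessary.

If $\lambda\,\sgn$ is not $D$-conjugate to $\lambda$, then Lemma \ref{lem:descent}(1) for the subring $\Z_2[\zeta]$ now gives \eqref{eq:goal}. Otherwise an odd power of $\varphi$ centralises $\sigma$, so $\varphi$ does, and $n=2$. Let $\kappa$ be the character of $\Q_2(\zeta_3)$ defined by $\sqrt{1+2\zeta_3}$. Then $\mu\kappa$ is $\varphi$-invariant, so it equals $\mu_1\circ N$ for a character $\mu_1$ of $\Q_2^\times$. After an unramified twist, $\mu_1(\varphi)=1$. By (G1) and (G3), $\tau(\chi)=\pm\tau(\mu_1)^2$. Hence, by (G2),
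\[
h(\chi)=\pm\big(r(\lambda)/\tau(\mu_1)\big)^2=\pm(1+2\zeta_3)y^2\quad\text{with }y\in F(\zeta)^\times.
\]
Since $R\otimes B$ consists of the pairs in $R[\zeta]^2$ congruent modulo $2$, this gives \eqref{eq:goal}.

\emph{Type \textup{(J)}.} Let $c_j\in\Z_p[C]$ be the idempotent of $\theta^j$; it commutes with $\varphi$. The element $\Tr_P\alpha$ is $1-\eps+p\eps$ times a generator of $\OO_T$. By (T2) and (G1), $\Phi$ agrees on tame characters with $\Det((1-\eps+p\eps)\varphi x)$ for some $x\in\Z_p[C]^\times$. Divide $\Phi$ by this function.

The idempotent $\eps'=(1-e_P)\sum_{j<b}c_j\in\fB$ has rank $\chi(1)b/m=\mathrm{sw}(\chi)$ on each wild irreducible $\chi$. So we can divide further by $\Det(\varphi\eps'+1-\eps')$ and, as before, by a power of $\Det(1-\sigma+e_P)\in\cN_p$. This leaves an equivariant function with unit values, equal to $1$ on tame characters and invariant under unramified twists.

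Put $\eps''=(1-e_P)\sum_{j<t}c_j\in\fB$. It has rank $1$ on each wild irreducible character of $I$, and $B=\eps''\Z_p[I]\eps''\cong(\Z_p[\zeta]^C)^t$ is a commutative maximal order. Apply Lemma \ref{lem:descent} with $\Lambda=\eps''\Z_p[D]\eps''$ and $\Gamma=\langle\varphi\eps''\rangle$. It shows that the remaining function lies in $\Det(\Lambda^\times+1-\eps'')\subseteq\Det(\fB^\times)$.

\subsection{Type (W)}
We take $\alpha$ with $\fP_L=\Z_p[D]\alpha$. Traces of such generators are again generators, so we may enlarge $L$ among weakly ramified extensions. We thus assume that $T=\Q_p(\mu_{q-1},\varpi)$, where $\varpi^m=p$, $q=p^f>2$ and $m\mid q-1$. We also assume that $L/T$ is the class field of $\varpi^\Z\mu_{q-1}U_T^2$.

Put $y=\pi^{1-q}$, where $\pi$ is a primitive $\varpi^2$-division point of the Lubin--Tate group of $X^q+\varpi X$. Then $v_L(y)=-1$. The element $\sigma_x\in P$ corresponding to $(1+[x]\varpi)^{-1}$ satisfies $\sigma_xy-y\equiv x\bmod\fP_L$. The characters of $P\cong\F_q$ are $\chi_a(\sigma_x)=\zeta^{\Tr(ax)}$, where $\zeta=\psi_{\Q_p}(1/p)$. As $P$ is cohomologically trivial over $D/P$, we have $D=P\rtimes H$ with $C\le H$. Let $\chi^t$ denote $\chi|_H$, viewed as a character of $D/P$.

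\emph{The Gauss sum.} A wild irreducible $\chi$ is induced from a character $\mu$ extending some $\chi_a$ to its stabiliser $PH_a$. The extension $T/T_a$, where $T_a=T^{H_a}$, is unramified. So $T_a$ has a uniformiser $\varpi_a\in\mu_{q-1}\varpi$. Let $\nu$ be the unramified character agreeing with $\mu$ on $H_a$; then $\chi^t=\Ind\,\nu$.

As $P$ is free over $\F_p[H_a]$, the transfer $(PH_a)^{\mathrm{ab}}\to P$ has kernel $H_a$. Hence $\mu/\nu$ is trivial on $\varpi_a$ and on the Teichm\"uller units. Summing first over $U^1/U^2$, we find
\[
\tau(\mu)=q_a\nu(\varpi_a)^{-m-1}g(\chi),\qquad\tau(\nu)=-\nu(\varpi_a)^{-m}.
\]
Here $q_a$ is the residue cardinality of $T_a$, and $g(\chi)=\psi_{T_a}(x_0\varpi_a^{-m-1})$ for a Teichm\"uller unit $x_0$. If $m>1$, then $g(\chi)=1$. If $m=1$, then $x_0=[a]$ and $g(\chi)=\zeta'^{\,\Tr[a]}$, where $\zeta'=\psi_{\Q_p}(p^{-2})$ and the trace is taken from $\Q_p([a])$. Setting $g=1$ on tame characters, we obtain
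\[
\tau(\chi)=\tau(\chi^t)\det(-p\varphi^{-1}\mid\chi^C/\chi^I)\,g(\chi).
\]

\emph{The resolvent.} Choose a $C$-invariant $z\in\varpi^{-1}\fP_L$ with $\Tr_Pz=1$, and put $\rho=r_P(z)$. The element $z\sum_{j=1}^m\varpi^j$ generates $\fP_L$ over $\OO_0[I]$, and its $I$-resolvent is $r_C(\sum_{j=1}^m\varpi^j)\rho$. By (T2) for $T/\Q_p$, modulo $\cU_p$ we have
\[
(\alpha|\chi)/\tau(\chi)\equiv p^{\dim\chi^I}\cdot\det(-\varphi\mid\chi^C/\chi^I)\cdot\Det(\rho)(\chi)/g(\chi).
\]
The first factor lies in $\cN_p$. Indeed, if $c$ generates $C$, it is the determinant of the unit $(1+c+\dots+c^{p-1})e_P+1-e_P$ of $\Z[1/p][D]$, because $c$ is conjugate to $c^p$. The second factor also lies in $\cN_p$, since $C$ acts freely on $P\setminus\{1\}$ and so $(1-e_P)\Z[1/p][D/C]$ is projective. It remains to prove that $\Det(\rho)/g\in\cU_p$.

Let $\AH$ be the Artin--Hasse exponential, and define $\gamma\in\Z_p[\zeta]$ by $\AH(\gamma)=\zeta$. Then $\gamma^{p-1}\in p\Z_p^\times$. For $x$ in any finite field of degree $n$ over $\F_p$, we have
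\begin{equation}\label{eq:AH}
\prod_{i<n}\AH(Z[x]^{p^i})=\AH(Z)^{\Tr[x]}.
\end{equation}
Following Raynaud \cite{Ra}, define $\Theta_j$ for $j\in\Z/f$ by $\chi_a(\Theta_j)=\gamma[a]^{p^j}$. By Stickelberger's congruence, $\Theta_j$ is a unit multiple of $\sum_{x\neq0}[x]^{-p^j}\sigma_x$. Also $\Theta_j^p\in p\Z_p^\times\Theta_{j+1}$, and $\sigma_x=\prod_j\AH(\Theta_j[x]^{p^j})$ by \eqref{eq:AH}. So the monomials $\Theta^{(n)}=\prod\Theta_j^{n_j}$, for $0\le n<q$ with base-$p$ digits $n_j$, form a basis of $\OO_0[P]$. The augmentation ideal $\mathfrak J$ has divided powers. Hence the logarithm identifies $\mathcal V=1+\fP_L\mathfrak J$ with $\fP_L\otimes\mathfrak J$, which is cohomologically trivial for the Galois action of $P$.

Put $\rho_0=\prod_{j=0}^{f-1}\AH(\Theta_jy^{p^j})$. Let $(S_n)$ be the Witt vector $[\sigma_xy^{p^j}]-[y^{p^j}]-[[x]^{p^j}]$ over $L$. Then $S_0\in\fP_L$. Each $S_n$ is a polynomial of degree less than $p^n$ in $y^{p^j}$ with coefficients in $\OO_L$, so $v(S_n)\ge-(p^n-1)/p$. On the other hand $\Theta_j^{p^n}\in p^{(p^n-1)/(p-1)}\mathfrak J$. Thus $\prod_n\AH(\Theta_j^{p^n}S_n)\in\mathcal V$, which says that
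\begin{equation}\label{eq:cocycle}
\sigma_x(\rho_0)\in\rho_0\,\sigma_x\,\mathcal V.
\end{equation}
Since $H^1(P,\mathcal V)=0$, some element of $\rho_0\mathcal V$ is a resolvent. It has augmentation $1$ and lies in the ring
\[
\mathcal R=\Big\{\sum_{n<q}z_n\Theta^{(n)}:v_L(z_n)\ge-n\Big\}\subset\varpi^{-1}\fP_L[P].
\]
It is therefore the resolvent of a generator of $\varpi^{-1}\fP_L$. Hence $\rho\in\rho_0\mathcal V\,\OO_T[P]^\times\subset\mathcal R$.

Suppose that $m>1$. Conjugation by $C$ preserves $\mathcal R$, and $\mathcal R\cap T[P]=\OO_T[P]$. The product $\prod_{c\in C}c\rho c^{-1}$ is fixed by the Galois action of $I$, so it lies in $1+\mathfrak J$. Its $m$th root in this pro-$p$ group has the same determinant as $\rho$. So $\Det(\rho)\in\cU_p$.

Suppose that $m=1$. Each $t\in\F_p^\times=\Gal(L(\zeta)/L)$ raises both $\chi_1(\rho_0)$ and $\zeta'$ to the power $[t]$. Hence $\chi_1(\rho_0)=\zeta'\AH(\gamma w)$ for some $w\in L$ with $v(w)>-1$. By \eqref{eq:cocycle} and (G2), $\sigma_xw-w\in\fP_L$ for all $x$. So $w\in T+\fP_L$, and hence $w\in\OO_T+\fP_L$. Now \eqref{eq:AH} gives $\Det(\rho_0)=g\,\Det(\AH(\Theta_0w))$. Therefore $\Det(\rho)/g\equiv\Det(w')$ modulo $\cU_p$, for some $w'\in\mathcal V$.

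By (G2), the values of $\Det(w')$ are fixed by $P$. So the sums of the coefficients of $\log w'$ over the conjugacy classes of $D$ lie in $\fP_L\cap T=p\OO_T$. Choose an element of $p\mathfrak J$ with the same sums. Its exponential lies in $\OO_T[P]^\times$ and has determinant $\Det(w')$. This completes the proof of Theorem \ref{thm:local}.\qed

\section{Leopoldt-type theorems}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:B}, in both assertions every wild prime has one of the three types. For each prime $\ell$, let $\alpha_\ell$ generate the valuation ring of the chosen completion over $\Z_\ell[D]$ or $\fB$. In type (J), multiply it by $(1-\eps+\ell\eps)^{-1}$. Then $\OO_{K,\ell}=\cM_\ell\alpha_\ell$. Let $a$ generate a normal basis of $K/\Q$, and write $\alpha_\ell=\lambda_\ell a$. Then $\OO_K\cong\cM\lambda$ for the finite id\`ele $\lambda=(\lambda_\ell)$ of $\Q[G]$.

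Let $\tau$ now be the product of the local functions of \S\ref{sec:review} over the ramified primes. The function $w=(a|\cdot)/\tau$ commutes with $\Gal(\overline\Q/\Q)$, and its sign at a symplectic character is the Artin root number \cite{Fr,Ma77}. So $w$, viewed as a finite id\`ele of the centre of $\Q[G]$, represents $W_{K/\Q}$.

The function $w\,\Det(\lambda_\ell)=(\alpha_\ell|\cdot)/\tau$ is equivariant. By Theorem \ref{thm:local}, (T2) and (T3), followed by (T1) for $G$, it lies in
\[
\Det(\Z_\ell[G]^\times)\cdot\Det(\fB^\times)\cdot\cN_\ell,
\]
where the last two factors occur only for wild $\ell$. An element of $\cN_\ell$ is a global reduced norm, and is the determinant of a unit of the group ring at every other prime. Also $\fB^\times$ acts on $\cM_\ell$ by right multiplication. So $w\,\Det(\lambda)$ is a product of a global reduced norm and of determinants of local automorphisms of $\cM$ and $\Z[G]$.

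If $\cM$ is locally free over $\fA_{K/\Q}$, this gives the first assertion, by Fr\"ohlich's id\`elic description of the class group \cite[\S49]{CR}. In general, $\mathrm{End}(\cM\oplus\Z[G])$ satisfies the Eichler condition. Its class group therefore classifies the lattices in the genus of $\cM\oplus\Z[G]$ \cite[\S51]{CR}. We have shown that $\OO_K\oplus\Z[G]$ and $\cM\oplus X$ have the same class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nil}]
In type (J) the inertia group is not nilpotent. A nilpotent group has no strongly $p$-embedded subgroup, and the normal closure of a $p$-subgroup is a $p$-group. So Theorem \ref{thm:B} reduces to the stated conditions. Under them $\cM$ is a ring, so $\cM=\fA_{K/\Q}$. A group of odd order has no irreducible symplectic character and satisfies the Eichler condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dih}]
We have $W_{K/\Q}=0$, and the Eichler condition holds. For $p=2$, use Corollary \ref{cor:nil}. Let $p$ be odd, and let $c\in G$ have order $p^n$. At $p$ we have $m\le2$, so type (J) does not occur. As all $p$-subgroups of $G$ are normal, local freeness at $p$ gives $\cM_p=\fA_{K/\Q,p}$.

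If $2$ is wild, then $|I|=2$ and Theorem \ref{thm:B}(2) holds. The order $\fA_{K/\Q,2}$ is maximal. Up to units, a generator of $\cM_2$ has determinant $\frac12$ on the characters of degree $2$, and $1$ on the linear characters. The same is true of
\[
\tfrac12(c+c^{-1})e_I+1-e_I\in\Z[1/2][G]^\times.
\]
Hence $[\cM]=0$.

Finally, let $p\ge5$ be wild and $n\ge2$. If $m=1$, we are in case (M1) and Theorem \ref{thm:B}(2) holds. If $m=2$, then $b=1$ and only type (W) is possible. Then $|I|=2p$ and $\ncl(I)=G$, and $I$ is not strongly $p$-embedded because $P$ is normal in $G$.
\end{proof}

\begin{example}\label{ex:swan}
Let $K$ be the maximal $3$-extension of $\Q(\sqrt{-1})$ in the ring class field of conductor $143$. Then $G=Q\rtimes C_2$ with $Q\cong C_3^2$. The only wild prime is $2$, and it satisfies Theorem \ref{thm:B}(1). So $\OO_K$ is locally free over $\fA_{K/\Q}=\Z[G]+\frac12\Z\Tr_G$, and $W_{K/\Q}=0$.

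Over $\Z[Q]$ the lattice $\cM$ has trivial class, since $\cM/\Z[G]\cong\F_2[Q]$. On the other hand $\fA_{K/\Q}/\Z[G]\cong\F_2$, so up to sign $\fA_{K/\Q}$ has the class of the Swan module $(2,\Tr_Q)$. This class generates the Swan subgroup of $\Cl(\Z[Q])$, which has order $3$ \cite{Ta78}. Hence $\OO_K$ is not free over $\fA_{K/\Q}$.
\end{example}

\end{document}
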